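# Gizatullin's theorem in every dimension, and a gap for dynamical degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a birational self-map of a complex projective variety with first dynamical degree 1 and unbounded degrees preserves a nontrivial rational fibration. This extends the theorem of Gizatullin, Cantat and Diller–Favre from surfaces to all dimensions, and answers a question of Urech. More strongly, a primitive map in dimension $d\ge2$ is either conjugate to a translation of a simple abelian variety, or has first dynamical degree at least $1+(20d)^{-10d^2}$. We also answer Xie's gap question for all complex threefolds.

## 1. Introduction

Varieties are irreducible, projective and complex. Let $f$ be a dominant rational self-map of a variety $X$ of dimension $d$, and let $H$ be ample. The dynamical degrees of $f$ are
$$\lambda_i(f)=\lim_n\deg_i(f^n)^{1/n},\qquad \deg_i(f^n)=(f^{n*}H)^i\cdot H^{d-i}.$$
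A *factor* of $f$ is a dominant rational self-map $g$ of a variety $X'$, together with a dominant rational map $\pi:X\dashrightarrow X'$ such that $\pi f=g\pi$. The map $f$ is *primitive* if it has no factor with $0<\dim X'<d$. Otherwise it *preserves a nontrivial fibration*.

### Previous results

**Invariant fibrations.** A birational map of a surface with $\lambda_1=1$ and unbounded degrees preserves a fibration (Gizatullin [Gi], Cantat [Ca], Diller–Favre [DF]). Urech [Ur] asked whether birational maps of polynomial degree growth always preserve a nontrivial fibration.

In higher dimension, maps of bounded growth are understood through Weil's regularization theorem; see Kuznetsova [Ku]. Lo Bianco [LB] treated hyperkähler manifolds of $K3^{[n]}$ or generalized Kummer type. Hu [Hu] recently proved that $\lambda_1=1$ forces polynomially bounded degrees. His theorem does not produce a fibration.

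**Gaps.** For birational maps of surfaces, $\lambda_1\notin(1,\lambda_L)$, where $\lambda_L=1.176\ldots$ is Lehmer's number (McMullen [Mc], Blanc–Cantat [BC]). Xie [Xi] proved a gap for self-maps of $\mathbb P^d$ of degree at most $D$, depending on both $d$ and $D$. He asked whether dominant rational maps have a gap depending only on the dimension.

### New results

Let $d\ge2$ and put $\delta_d=(20d)^{-10d^2}$.

**Theorem A.** *If $f$ is primitive, then either $\lambda_1(f)\ge1+\delta_d$, or $f$ is birationally conjugate to a translation of a simple abelian variety. In particular, if $\lambda_1(f)=1$ and $\deg_1(f^n)$ is unbounded, then $f$ preserves a nontrivial fibration.*

**Theorem B.** *If $\lambda_1(f)<1+\delta_d$, then $f$ is birational and at least one of the following holds.*

1. *There is a nonconstant $\phi\in\mathbb C(X)$ with $\phi\circ f=a\phi+b$, where $a\in\mathbb C^*$ and $b\in\mathbb C$.*
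2. *A translation of a positive-dimensional simple abelian variety is a factor of $f$.*

**Corollary C.** *Suppose that $X$ is smooth, $H^1(X,\mathcal O_X)=0$ and $\lambda_1(f)<1+\delta_d$. Then $f$ preserves a pencil of hypersurfaces. If also $\kappa(X)\ge0$, then $f$ has a nonconstant invariant rational function.*

Thus every Cremona transformation with $\lambda_1=1$ preserves a pencil. On any simply connected projective Calabi–Yau or hyperkähler manifold, a birational map with a Zariski dense orbit has $\lambda_1\ge1+\delta_d$.

**Theorem D.** *No dominant rational self-map of a threefold has $1<\lambda_1<1+\delta_3$.*

Log-concavity gives $\lambda_1^{1/(d-1)}\le\lambda_i\le\lambda_1^i$ for $0<i<d$, so Theorems A and D also give gaps for the other dynamical degrees. We do not settle Xie's question for imprimitive maps in dimension at least four, or in positive characteristic.

### Method

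Böhning–von Bothmer–Sosna [BBS] consider gaps for dynamical degrees and suggest that special dynamical degrees should force special dynamics. As with their generalized Picard–Manin spaces, we let $f$ act on the classes of all birational models at once, where iteration is functorial (see also [BFJ, DaF]).

In that space, a small dynamical degree yields an almost invariant polarization. We use it to prove zero estimates along orbits in $X$ and in $X\times X$. A determinant of jets on $X\times X$ then vanishes to high order along the graphs of many iterates of $f$. This is impossible unless $f\times f$ has a nonconstant invariant function.

Several ingredients adapt known ideas.

- Lemma 1 uses the foliation method of Miyaoka and Campana–Păun [CP].
- Lemma 2 is a form of the differentiation lemma of Ein–Küchle–Lazarsfeld [EKL].
- The link between small Seshadri constants and fibrations is due to Nakamaye and Hwang–Keum [HK]. The chains in Lemma 3 are those of Campana's quotient.
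- The determinant is modelled on Laurent's interpolation determinants and on extactic divisors [Pe]. I also recall jet determinants vanishing along diagonals from recent work on canonical bundles, but can give no precise reference.
- The passage from invariants of $f\times f$ to translations is due to Bell–Moosa–Satriano [BMS]. We prove the case we need.

## 2. Conventions and quoted results

We may take $X$ smooth. A *model* of $X$ is a smooth variety $Y$ with a birational morphism to $X$. Divisors have rational coefficients and are identified with their pullbacks to higher models. Canonical divisors carry a subscript, since they depend on the model.

We write $D\le D'$ if $D'-D$ is pseudo-effective, allowing real coefficients in such inequalities. A birational map $f$ acts on $\varinjlim_Y N^1(Y)$. This action preserves nefness, bigness and $\le$, and satisfies $(f^n)^*=(f^*)^n$.

We use the following standard results.

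**(F1) Siu's inequality** [La, 2.2.15]. If $Q$ is nef and $A$ is nef and big, then $Q\le d\,\frac{Q\cdot A^{d-1}}{A^d}A$.

**(F2) Fujita approximation** [La, 11.4.4]. If $M$ is big, some model carries an ample $A\le M$ with $A^d\ge\frac12\operatorname{vol}(M)$.

**(F3) Seshadri constants** [La, §5.1]. For $A$ ample, let $\varepsilon(A,x)=\inf_{\Gamma\ni x}A\cdot\Gamma/\operatorname{mult}_x\Gamma$. Then $0<\varepsilon(A,x)^d\le A^d$. Also $\varepsilon(A,x)=\lim l(m)/m$, where $mA$ is integral and $l(m)$ is the largest order of jets that it separates at $x$.

**(F4) Slopes** [GKP]. Call a curve class $\gamma$ movable if it is nonnegative on effective divisors. Torsion-free sheaves have Harder–Narasimhan filtrations for the slope $\mu_\gamma$. The slopes $\mu_\gamma^{\max}$ and $\mu_\gamma^{\min}$ are additive under tensor product modulo torsion.

**(F5) Dynamical degrees** [DS, DN]. The $\lambda_i$ are birational invariants and are log-concave in $i$. The number $\lambda_d$ is the topological degree. If $f$ is birational, then $\lambda_1(f^{-1})=\lambda_{d-1}(f)$. For a factor $g$,
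$$\lambda_1(f)=\max\{\lambda_1(g),\lambda_1(f|\pi)\},$$
where $\lambda_1(f|\pi)$ is the growth rate of degrees on a general fibre of positive dimension.

**(F6) Weil's theorem** ([We]; see [CX]). If $f$ is birational and $\deg_1(f^n)$ is bounded for $n\in\mathbb Z$, then $f$ is conjugate to an automorphism of a projective variety $X'$ having an iterate in $\operatorname{Aut}^0(X')$.

## 3. A bound for tensors

**Lemma 1.** *Let $A$ be ample on $X$, with $\varepsilon(A,x)\ge\varepsilon>0$ for a Zariski dense set of points $x$. Let $Y$ be any model.*

*(a) We have $K_Y+\frac{d+1}{\varepsilon}A\ge0$.*

*(b) If $D$ is an integral divisor and $H^0(Y,\Omega_Y^{\otimes p}(D))\ne0$, then $D+p\big(K_Y+\frac{2d-1}{\varepsilon}A\big)\ge0$.*

*Proof.* Let $\mathcal F\subset T_Y$ be a saturated subsheaf of rank $r\ge1$ that is closed under the Lie bracket. It is a subbundle on an open set $U$ whose complement has codimension at least two.

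On $U$, the $l$-jets of sections of $mA$ along the leaves form a vector bundle $J$. It is a quotient of the usual jet bundle, and has a filtration with quotients $\operatorname{Sym}^i\mathcal F^\vee(mA)$ for $0\le i\le l$. Hence
$$c_1(J)=\binom{l+r}{r}\Big(mA-\frac{l}{r+1}c_1(\mathcal F)\Big).$$
Fix a rational ratio $l/m<\varepsilon$ and take $m$ large and divisible. By (F3), global sections of $mA$ generate $J$ at some point. So $\det J$ has a nonzero section, which extends across $Y\setminus U$. Letting $l/m\to\varepsilon$ gives
$$c_1(\mathcal F)\le\frac{r+1}{\varepsilon}A.\tag{1}$$
Taking $\mathcal F=T_Y$ proves (a).

Now fix a movable class $\gamma$. We claim that $\mu_\gamma^{\max}(T_Y)\le\frac2\varepsilon A\cdot\gamma$. We may assume that the maximal destabilizing subsheaf $\mathcal F$ has slope $\mu>0$. The bracket induces an $\mathcal O_Y$-linear map $\mathcal F\otimes\mathcal F\to T_Y/\mathcal F$. This map vanishes by (F4), since $2\mu>\mu_\gamma^{\max}(T_Y/\mathcal F)$. So (1) applies and proves the claim.

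Put $P=K_Y+\frac{2d-1}{\varepsilon}A$. By duality, every torsion-free quotient of $\Omega_Y$ has slope at least $-\frac2\varepsilon A\cdot\gamma$. So every nonzero subsheaf of $\Omega_Y$ has degree at most $P\cdot\gamma$. This number is nonnegative by (a), and therefore $\mu_\gamma^{\max}(\Omega_Y)\le P\cdot\gamma$.

An inclusion $\mathcal O(-D)\subset\Omega_Y^{\otimes p}$ now gives $(D+pP)\cdot\gamma\ge0$ by (F4). This holds for every movable $\gamma$, which proves (b). ∎

## 4. Zero estimates

Let $k\subset\mathbb C$ be a countable algebraically closed field. Let $Z$ be a smooth variety of dimension $e\ge2$ and $B$ an ample divisor, both defined over $k$.

A point of $Z(\mathbb C)$ is *generic* if it lies on no proper subvariety defined over $k$. The group $G=\operatorname{Aut}(\mathbb C/k)$ acts transitively on generic points. It preserves multiplicities of curves and their intersection numbers with $k$-divisors. Hence $\varepsilon(B,z)$ has the same value $\varepsilon(B)$ at all generic points.

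In this section a *curve* is an irreducible complex curve containing a generic point. All but countably many of its points are then generic. Birational maps over $k$ are local isomorphisms at generic points. So we identify generic points, and curves via strict transform, on all models over $k$.

If $D\le D'$ are defined over $k$, then $D\cdot\Gamma\le D'\cdot\Gamma$ for every curve $\Gamma$. Indeed, $D'-D$ is a limit of effective $k$-divisors, and none of these contains $\Gamma$.

A *section of size $b$* is a nonzero element of $H^0(Y,Q)\otimes_k\mathbb C$, where $Y$ is a model over $k$ and $Q\le bB$ is an integral $k$-divisor.

**Lemma 2.** *Let $z_1,\dots,z_n$ be distinct generic points of a curve $\Gamma$, with $B\cdot\Gamma\le r\sum_i\operatorname{mult}_{z_i}\Gamma$. If a section $s$ of size $b$ has order at least $\nu$ at every $z_i$, then it has order at least $\nu-br$ at every generic $y\in\Gamma$.*

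*Proof.* View $s$ as an element of $k(Z)\otimes_k\mathbb C$. This does not change its order at generic points. A $k$-derivation $\partial$ of $\mathbb C$ acts on this ring by $1\otimes\partial$ and preserves $H^0(Y,Q)\otimes\mathbb C$. By the Leibniz rule, it lowers the order at any generic point by at most one.

Choose a transcendence basis $t_1,\dots,t_e$ of $k(Z)$. The functions $u_j=t_j-t_j(y)$ are local coordinates at $y$. The numbers $t_j(y)$ are algebraically independent over $k$, so there are derivations $\partial_i$ of $\mathbb C$ with $(1\otimes\partial_i)u_j=\delta_{ij}$. On initial forms at $y$, they act as $\partial/\partial u_i$.

Put $l=\operatorname{ord}_ys$. Applying $l$ of these derivations gives a section $s'$ of $Q$ with $s'(y)\ne0$ and $\operatorname{ord}_{z_i}s'\ge\nu-l$ for all $i$. Therefore
$$(\nu-l)\sum_i\operatorname{mult}_{z_i}\Gamma\le Q\cdot\Gamma\le br\sum_i\operatorname{mult}_{z_i}\Gamma.\qquad∎$$

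Let $\mathcal C$ be a $G$-stable set of pairs $(\Gamma,z)$, where $z$ is a generic point on the curve $\Gamma$. Let $I(\mathcal C)\subset k(Z)$ be the field of functions that are constant on each of these curves. It is algebraically closed in $k(Z)$. If $\mathcal C\neq\emptyset$, it is a proper subfield, so its transcendence degree is less than $e$.

A *step* goes from $z$ to any generic point of a curve $\Gamma$ with $(\Gamma,z)\in\mathcal C$. Let $S_j(z)$ be the set of points reachable from $z$ in at most $j$ steps.

**Lemma 3.** *If $I(\mathcal C)=k$, then $S_e(z)$ is Zariski dense for every generic $z$.*

*Proof.* Embed $Z$ in a projective space over $k$. Suppose that $z\mapsto T(z)$ assigns closed subsets of $Z$ to generic points, equivariantly for $G$. The degree $m$ part of the ideal of $T(z)$ is a point of a Grassmannian fixed by $\operatorname{Aut}(\mathbb C/k(z))$. It is therefore defined over $k(z)$. By transitivity, it equals $\psi_m(z)$ for a single $k$-rational map $\psi_m$ and all generic $z$.

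Let $T_j(z)$ be the closure of $S_j(z)$, and let $T_\infty(z)$ be the closure of $\bigcup_jS_j(z)$.

First take $T=T_\infty$. A step from $z$ to $y$ gives $T_\infty(y)\subset T_\infty(z)$, so $\psi_m(z)\subset\psi_m(y)$. These spaces have the same dimension, so they are equal. Thus $\psi_m$ is constant on the curves of $\mathcal C$, and hence constant, because $I(\mathcal C)=k$. So $T_\infty(z)$ does not depend on $z$. Since it contains $z$, it equals $Z$.

Now suppose that $\dim T_{j+1}(z)=\dim T_j(z)$. Let $V$ be a component of $T_j(z)$ of maximal dimension. It is also a component of $T_{j+1}(z)$. The points $y\in S_j(z)\cap V$ on no other component of $T_{j+1}(z)$ are dense in $V$. Since curves are irreducible, these points satisfy $T_1(y)\subset V$.

Apply the first paragraph to $T=T_1$. For each $m$, the condition that $\psi_m(y)$ contain the degree $m$ part of the ideal of $V$ is closed on the domain of $\psi_m$. That domain contains all generic points. Hence $T_1(y)\subset V$ for every generic $y\in V$. It follows that $Z=T_\infty(y)\subset V$.

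So $\dim T_j(z)$ increases strictly with $j$ until it reaches $e$. ∎

Let $F$ be a birational self-map of $Z$ over $k$, and let $C\ge1$.

**Lemma 4 (one point).** *Suppose that $F$ is primitive and $F^*B\le CB$. Put $\theta=eC^{e-1}$. Then every section of size $b$ has order at most $\theta\varepsilon(B)b$ at every generic point. Consequently $(B^e)^{1/e}\le\theta\varepsilon(B)$.*

*Proof.* Fix $r>\varepsilon(B)$. For $i\ge0$, let $\mathcal C_i$ be the set of pairs $(\Gamma,z)$ with $B\cdot\Gamma\le C^ir\operatorname{mult}_z\Gamma$. Put $I_i=I(\mathcal C_i)$. These fields decrease, and $\operatorname{trdeg}_k I_0\le e-1$.

The map $F$ sends $\mathcal C_i$ into $\mathcal C_{i+1}$, so $F^*I_{i+1}\subset I_i$. If $I_{i+1}=I_i$, this field defines a factor of $F$, and primitivity forces $I_i=k$. Otherwise the transcendence degree drops. Hence $I_{e-1}=k$.

Suppose that a section of size $b$ has order $\nu$ at $z$. Using steps in $\mathcal C_{e-1}$, Lemma 2 shows that it has order at least $\nu-eC^{e-1}rb$ on $S_e(z)$. This set is dense by Lemma 3, so $\nu\le\theta rb$. Now let $r\to\varepsilon(B)$.

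For the last assertion, $H^0(Z,mB)$ injects into the jets of order $\lfloor\theta\varepsilon(B)m\rfloor$ at $z$. Compare dimensions as $m\to\infty$. ∎

**Lemma 5 (an orbit segment).** *Suppose that $F$ has no nonconstant invariant function. Let $q\ge1$ be an integer and $0<r\le\varepsilon(B)$, with $B^e<qr^e$. Assume that $F^{n*}B\le CB$ for $|n|\le eq$. Then, for every section $s$ of size $b$ and every generic $z$,*
$$\min_{|n|\le eq}\operatorname{ord}_{F^nz}s\le eCrb.$$

*Proof.* No iterate $F^n$ with $n\ne0$ has a nonconstant invariant function, as one sees by taking elementary symmetric functions of its finite $F$-orbit. In particular, the points $z_n=F^nz$ are distinct.

Blow up $z_0,\dots,z_{q-1}$, with total exceptional divisor $E$. The class $B-rE$ has negative top self-intersection, so it is not nef. It is positive on curves inside $E$. Hence there is a curve $\Gamma\subset Z$ with
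$$B\cdot\Gamma<r\sum_{n=0}^{q-1}\operatorname{mult}_{z_n}\Gamma.\tag{2}$$
Since $r\le\varepsilon(B)$, this curve contains two distinct points $z_a,z_{a'}$ of the segment.

Let $\mathcal C$ be the $G$-orbit of $(\Gamma,z_a)$. Any $\phi\in I(\mathcal C)$ satisfies $\phi(F^az)=\phi(F^{a'}z)$. As $z$ is generic, $\phi$ is invariant under $F^{a-a'}$. Thus $I(\mathcal C)=k$.

Let $\nu$ be the minimum in the statement. We show by induction on $j\le e$ that
$$\operatorname{ord}_{F^nx}s\ge\nu-jCrb\qquad\text{for }x\in S_j(z),\ |n|\le(e-j)q.$$
This holds for $j=0$. Consider a step from $x\in S_j(z)$ to $y$ along $\Gamma'=\sigma\Gamma$, where $\sigma\in G$ and $x=\sigma z_a$. For $|i|\le(e-j-1)q$, inequality (2) gives
$$B\cdot F^i\Gamma'\le C\,B\cdot\Gamma'<Cr\sum_{n=0}^{q-1}\operatorname{mult}_{F^{i+n-a}x}(F^i\Gamma').$$
The induction hypothesis applies at all points in this sum. Lemma 2 then gives the required bound at $F^iy$.

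Finally, $S_e(z)$ is dense by Lemma 3, so $\nu\le eCrb$. ∎

## 5. An adjoint polarization

Fix the constants
$$C=20d,\qquad\theta=dC^{d-1},\qquad\eta=\frac1{3000d^3\theta},\qquad q=C^{2d(2d+5)},\qquad N=2dq.$$
This section and the next prove the main technical result.

**Proposition 6.** *Let $f$ be a primitive birational self-map of $X$. Suppose that a nef and big divisor $L$ on some model satisfies $f^{n*}L\le2L$ for $|n|\le N$. Then $f\times f$ has a nonconstant invariant rational function.*

Assume, for a contradiction, that $f\times f$ has no such function. Then $f$ has none either. In particular $f$ has infinite order, so $X$ is not of general type.

**Lemma 7.** *After rescaling $L$ and replacing $X$ by a model carrying $L$, there is an ample divisor $A$ on $X$ with the following properties. For every model $Y$, put $M_Y=K_Y+L$.*

*(a) We have $A\le M_Y$. If $|n|\le N$ and $f^n$ induces a morphism $Y\to X$, then $f^{n*}A\le4M_Y$.*

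*(b) If $Q$ is nef on $Y$ and $Q\le bM_Y$ with $b>0$, then $Q\le5db\,A$.*

*(c) The Seshadri constant $\varepsilon$ of $A$ at a very general point is at most $d+1$.*

*Proof.* Assume that $L$ lives on $X$, and put $a=\inf\{t\ge0:K_X+tL\text{ is big}\}$.

If $a=0$, choose a rational $t>0$ with $\operatorname{vol}(K_X+tL)\le1$. This is possible because $\operatorname{vol}(K_X)=0$. If $a>0$, choose a rational $t\in[3a/2,2a)$. Then $K_X+\frac t2L$ is not pseudo-effective. In both cases $K_X+tL$ is big and $K_X+\frac{2t}3L\ge0$.

Replace $L$ by $tL$. Now $M_X$ is big and
$$L\le3M_X,\qquad\text{and either }\operatorname{vol}(M_X)\le1\text{ or }K_X+M_X\not\ge0.\tag{3}$$
On a higher model, the canonical divisor increases by an effective exceptional divisor. So (3) persists, and $\operatorname{vol}(M_Y)$ does not depend on $Y$. By (F2), we may assume that $X$ carries an ample $A\le M_X$ with $\operatorname{vol}(M_X)\le2A^d$.

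(a) Clearly $A\le M_X\le M_Y$. If $g_n:Y\to X$ is the birational morphism induced by $f^n$, then
$$g_n^*A\le g_n^*K_X+f^{n*}L\le K_Y+2L\le4M_Y.$$

(b) Nefness and monotonicity of the volume give
$$A^d+\frac{Q\cdot A^{d-1}}b\le\Big(A+\frac Q{db}\Big)^d\le\Big(1+\frac1d\Big)^d\operatorname{vol}(M_Y)\le6A^d.$$
Now apply (F1).

(c) If $\operatorname{vol}(M_X)\le1$, then $\varepsilon\le1$. Otherwise, $\varepsilon\ge d+1$ would give $0\le K_X+A\le K_X+M_X$ by Lemma 1(a), contrary to (3). ∎

Fix a model $Y$ on which every $f^n$ with $|n|\le N$ induces a morphism $g_n:Y\to X$. Write $A_n=g_n^*A$ and $M=M_Y$. By Lemma 7,
$$A_n\le4M\quad\text{and}\quad A_n\le CA\qquad(|n|\le N).$$
Choose a field $k$ as in §4 over which all these data are defined. Lemma 4 applies to $(X,f,A)$, so $(A^d)^{1/d}\le\theta\varepsilon$.

On $X\times X$ we use $B=\operatorname{pr}_1^*A+\operatorname{pr}_2^*A$. Taking products of sections in (F3) gives $\varepsilon(B)\ge\varepsilon$. Also
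$$B^{2d}=\binom{2d}d(A^d)^2\le(2\theta\varepsilon)^{2d}.$$
Put $r=\eta\varepsilon/(2dC)$. Then $r\le\varepsilon$, and
$$\frac{2\theta\varepsilon}r=12000\,d^6C^{2d-1}<C^{2d+5}=q^{1/2d}.$$
So Lemma 5 applies to both $(X,f,A)$ and $(X\times X,f\times f,B)$. In both cases, writing $F$ for the map, we get
$$\min_{|n|\le N}\operatorname{ord}_{F^nz}s\le\eta\varepsilon b\tag{4}$$
for every generic $z$ and every section $s$ of size $b$.

We next extend the estimates on $X$ from line bundles to tensors.

**Lemma 8.** *Let $D\le bM$ be an integral divisor on $Y$, with $b>0$. Let $\omega$ be a nonzero complex section of $\Omega_Y^{\otimes p}(D)$, and let $x$ be generic. Then*
$$\operatorname{ord}_x\omega\le(d-1)p+5d\theta(\varepsilon b+3dp),\tag{5}$$
$$\min_{|n|\le N}\operatorname{ord}_{f^nx}\omega\le(d-1)p+5d\eta(\varepsilon b+3dp).\tag{6}$$

*Proof.* For (5), put $\Sigma=\{x\}$ and $\alpha=\theta$. For (6), put $\Sigma=\{f^nx:|n|\le N\}$ and $\alpha=\eta$. Let $\nu$ be the least order of $\omega$ on $\Sigma$. We may assume that $\nu'=\nu-(d-1)p$ is positive.

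Let $\widetilde Y$ be the blow-up of $\Sigma$, with total exceptional divisor $E$. Then $\omega$ gives a nonzero section of $\Omega_{\widetilde Y}^{\otimes p}(D-\nu E)$. Since $K_{\widetilde Y}=K_Y+(d-1)E$, Lemma 1(b) gives
$$\nu'E\le D+p\Big(K_Y+\frac{2d-1}\varepsilon A\Big)\le\Big(b+\frac{3dp}\varepsilon\Big)M.$$
The second inequality uses $K_Y\le M$, $A\le M$ and $\varepsilon\le d+1$.

Take a rational $b'>b+3dp/\varepsilon$. Then $b'M-\nu'E$ is big. So, for some $m>0$, a nonzero section $s$ of $mb'M$ has order at least $m\nu'$ at every point of $\Sigma$.

Resolve the base locus of $|mb'M|$ over $k$. The moving part $Q$ is nef, and $Q\le5dmb'A$ by Lemma 7(b). The fixed part contains no generic point. Removing it turns $s$ into a section of size $5dmb'$ with the same orders on $\Sigma$. Lemma 4, respectively (4), gives $\nu'\le5d\alpha\varepsilon b'$. Let $b'$ decrease to $b+3dp/\varepsilon$. ∎

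## 6. The determinant

We now finish the proof of Proposition 6. Put $c=28d^2\theta$ and $\beta=1/(2c)$. Let $m$ tend to infinity through integers with $mA$ integral. Set
$$W=H^0(X\times X,mB)=H^0(X,mA)^{\otimes2},\qquad R=\dim W,$$
$$l=\lfloor\beta\varepsilon m\rfloor,\qquad h=\lfloor\eta\varepsilon m\rfloor.$$
Since $A^d\ge\varepsilon^d$,
$$R\ge(1+o(1))\frac{(\varepsilon m)^{2d}}{(d!)^2}.\tag{7}$$

**Step 1. Many sections vanish along each graph.** For $|j|\le N$, let $W_j\subset W$ consist of the sections whose pullback under $g_0\times g_j$ vanishes to order at least $l$ along the diagonal of $Y\times Y$. Filtering by powers of the ideal of the diagonal gives
$$\operatorname{codim}W_j\le\sum_{i<l}h^0\big(Y,\operatorname{Sym}^i\Omega_Y\otimes\mathcal O(mA+mA_j)\big).$$
Here $mA+mA_j\le5mM$ and $i\le\varepsilon m$. By (5), a nonzero section of one of these bundles has order at most
$$\big(d-1+5d\theta(5+3d)\big)\varepsilon m\le c\varepsilon m$$
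at a generic point. Counting jets at that point gives
$$\operatorname{codim}W_j\le\sum_{i<l}\binom{i+d-1}{d-1}\binom{\lfloor c\varepsilon m\rfloor+d}d=(1+o(1))(\beta c)^d\frac{(\varepsilon m)^{2d}}{(d!)^2}.$$
Since $(\beta c)^d\le1/4$, inequality (7) shows that, for large $m$,
$$\dim W_j\ge R/2\qquad(|j|\le N).\tag{8}$$
For every generic $x'\in X$, the map $g_0\times g_j$ is a local isomorphism at $(x',x')$. So each element of $W_j$ has order at least $l$ at $(x',f^jx')$.

**Step 2. A nonzero determinant.** Fix a generic point $(x,y)$ of $X\times X$, and write $x_n=f^nx$. Let $J^h$ denote the bundle of $h$-jets. Consider the vector bundle
$$\mathcal E=\bigoplus_{|n|\le N}J^h(mA)|_{x_n}\otimes_{\mathbb C}J^h(mA_n)$$
on $Y$, in which each first factor is a constant vector space. Define
$$\Phi:W\to H^0(Y,\mathcal E),\qquad s\otimes t\mapsto\big(j^h_{x_n}s\otimes j^h(g_n^*t)\big)_n.$$
If $\Phi(u)$ vanishes at $y$, then $u$ has order at least $h+1>\eta\varepsilon m$ at all points $(f^nx,f^ny)$ with $|n|\le N$. By (4) on $X\times X$, this forces $u=0$.

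Hence, for a basis $u_1,\dots,u_R$ of $W$, the section
$$\Delta=\Phi(u_1)\wedge\dots\wedge\Phi(u_R)\in H^0\big(Y,\textstyle\bigwedge^R\mathcal E\big)$$
is nonzero. Changing the basis multiplies it by a nonzero constant.

**Step 3. The determinant vanishes along the orbit of $x$.** Let $|j|\le N$ and $u\in W_j$. By Step 1, $u$ has order at least $l$ at $(x_n,x_{n+j})$ for every $n$.

The map $g_n$ is a local isomorphism at $x_j$ and sends it to $x_{n+j}$. In local coordinates $(\xi,\zeta)$ centred at $(x_n,x_{n+j})$, the $n$-th component of $\Phi(u)$ has entries
$$\partial_\xi^I\partial_\zeta^Ju(0,\zeta),\qquad|I|,|J|\le h.$$
So $\Phi(u)$ has order at least $l-2h$ at $x_j$, and $l-2h>0$ for large $m$. For each $j$, choose a basis of $W$ that extends a basis of $W_j$. By (8),
$$\operatorname{ord}_{x_j}\Delta\ge\frac R2(l-2h)\qquad\text{for all }|j|\le N.\tag{9}$$

**Step 4. The contradiction.** The bundle $\mathcal E$ has a filtration by subbundles with quotients $\operatorname{Sym}^i\Omega_Y\otimes\mathcal O(mA_n)$, where $i\le h$ and $|n|\le N$. So $\mathcal E^{\otimes R}$ has a filtration by subbundles whose quotients are tensor products of $R$ such bundles.

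View $\Delta$ as a section of $\mathcal E^{\otimes R}$. Take the smallest member of this filtration that contains $\Delta$, and project to the corresponding quotient. We obtain a nonzero section of $\Omega_Y^{\otimes p}(D)$ with
$$p\le hR,\qquad D=m(A_{n_1}+\dots+A_{n_R})\le4mR\,M.$$
This section still satisfies (9), because the filtration is by subbundles. So (6) gives
$$\frac R2(l-2h)\le(d-1)hR+5d\eta\,(4\varepsilon mR+3dhR).$$
Divide by $R\varepsilon m$ and let $m\to\infty$. Since $3d\eta\le1$,
$$\frac\beta2\le d\eta+5d\eta(4+3d\eta)\le26d\eta.$$
Substituting $\beta=1/(56d^2\theta)$ and $\eta=1/(3000d^3\theta)$ gives $3000\le2912$. This contradiction proves Proposition 6. ∎

## 7. Proofs of Theorems A and B and Corollary C

Suppose that $\lambda_1(f)<1+\delta_d$. We have
$$\frac{dN}{\log2}<3d^2q<C^{4d^2+10d+2}\le C^{10d^2}=\delta_d^{-1}.$$
Hence $\lambda_1(f)^d<2^{1/N}$. By (F5), $f$ is birational, and both $\lambda_1(f)$ and $\lambda_1(f^{-1})$ are less than $2^{1/N}$.

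### Proof of Theorem A

Assume also that $f$ is primitive.

**An almost invariant polarization.** Choose a rational $\rho$ with $\lambda_1(f^{\pm1})<\rho<2^{1/N}$. Put $H_n=f^{n*}H$. By (F1), for large $T$ we have
$$H_{\pm(T+1)}\le\rho^T(\rho-\rho^{-1})H.$$
The divisor $L=\sum_{|n|\le T}\rho^{-|n|}H_n$ is nef and big. Comparing coefficients gives
$$\rho L-(f^{\pm1})^*L\ge(\rho-\rho^{-1})H-\rho^{-T}H_{\pm(T+1)}\ge0.$$
Thus $f^{n*}L\le2L$ for $|n|\le N$. By Proposition 6, there is a nonconstant rational function $\phi$ on $X\times X$ with $\phi(fx,fy)=\phi(x,y)$.

**The degrees are bounded.** By symmetry, assume that $\phi$ depends on $x$. Choose a countable algebraically closed field of definition for $X,f,H,\phi$. For generic $y$, the function $\phi_y=\phi(\cdot,y)$ is nonconstant and satisfies $\phi_y\circ f=\phi_{f^{-1}y}$.

These functions generate an $f$-invariant subfield of $\mathbb C(X)$. By primitivity it has transcendence degree $d$. So some $\phi_{y_1},\dots,\phi_{y_d}$ are algebraically independent.

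Let $P_y$ be the nef class $\phi_y^*\mathcal O_{\mathbb P^1}(1)$. Then $\sum_iP_{y_i}$ is big, so $H\le b\sum_iP_{y_i}$ for some $b>0$. The number $P_y\cdot H^{d-1}$ is the degree of the polar divisor of $\phi_y$. It is the same for all generic $y$, since they are conjugate. Therefore
$$\deg_1(f^n)\le b\sum_iP_{f^{-n}y_i}\cdot H^{d-1}$$
is bounded for $n\in\mathbb Z$.

**The map is a translation.** By (F6), we may assume that $f$ generates a dense subgroup of a commutative algebraic group $\mathcal G$ acting faithfully on $X$. Since $f$ is primitive and $d\ge2$, it has no nonconstant invariant function. By Rosenlicht's theorem on rational quotients, $\mathcal G$ has a dense orbit.

The stabilizer of a point in that orbit is trivial, by commutativity and faithfulness. So $\mathcal G$ is connected, $X$ is birational to $\mathcal G$, and $f$ is a translation.

By primitivity, $\mathcal G$ has no closed subgroup of dimension strictly between $0$ and $d$. In particular it contains neither $\mathbb G_a$ nor $\mathbb G_m$. By Chevalley's structure theorem, it is a simple abelian variety. Translations have bounded degrees, which gives the last assertion of Theorem A. ∎

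### Proof of Theorem B

Choose a factor $g$ of least positive dimension $e$, taking $g=f$ if $f$ is primitive. Then $\lambda_1(g)\le\lambda_1(f)$.

If $e\ge2$, then $g$ is primitive and $\delta_d\le\delta_e$. Theorem A gives alternative 2.

If $e=1$, then $g$ is an automorphism of a smooth curve. If it has finite order, it has a nonconstant invariant function. Otherwise it is a translation of an elliptic curve or an automorphism of $\mathbb P^1$. In the last case it is affine in a suitable coordinate. Each case gives alternative 1 or 2. ∎

### Proof of Corollary C

Since $H^1(X,\mathcal O_X)=0$, alternative 1 of Theorem B holds. The algebraic closure of $\mathbb C(\phi)$ in $\mathbb C(X)$ is the function field of a curve, which must be $\mathbb P^1$. So $f$ preserves a fibration over $\mathbb P^1$ with connected fibres, and acts on the base by an automorphism.

When $\kappa(X)\ge0$, such a base automorphism has finite order ([NZ, Proposition 2.3]; also [LB, Theorem A]). This gives a nonconstant invariant function. ∎

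## 8. Proof of Theorem D

Suppose that $d=3$ and $1<\lambda:=\lambda_1(f)<1+\delta_3$. By Theorems A and B, $f$ is birational and preserves a nontrivial fibration, which we take to have connected fibres. If the base is a surface, then (F5) shows that the base map has first dynamical degree $\lambda$. This contradicts the surface gap [BC]. So the base is a curve.

Let $S$ be the geometric generic fibre, a surface over the algebraic closure $\mathbb K$ of the function field of the base. Extend the base automorphism to $\mathbb K$. Then $f$ induces a semilinear automorphism of $\mathbb K(S)$, as in [AX].

This gives an isometry $\varphi$ of the Picard–Manin space $\varinjlim N^1(S')$, where $S'$ runs over the models of $S$. It acts on the associated hyperbolic space, in which $\cosh\operatorname{dist}(u,v)=u\cdot v$. By (F5),
$$\lim_{n\to\infty}\tfrac1n\operatorname{dist}(u,\varphi^nu)=\log\lambda>0.\tag{10}$$
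So $\varphi$ is loxodromic, and fixes no nonzero nef class. We go through the classification of surfaces.

**If $\kappa(S)\ge1$,** then $\varphi$ fixes the canonical class of the minimal model, which is impossible.

**If $S$ is ruled and irrational,** then $\varphi$ fixes the class of an Albanese fibre, which is again impossible.

**If $\kappa(S)=0$,** uniqueness of the minimal model shows that $\varphi$ preserves its Néron–Severi lattice. So $\lambda$ is the spectral radius of an integer matrix of size at most $20$. By Schinzel–Zassenhaus [SZ], a nonzero algebraic integer of degree at most $20$ that is not a root of unity has a conjugate of modulus greater than $1+4^{-12}$. This contradicts $\lambda<1+\delta_3$.

**If $S$ is rational,** we use the infinite Weyl group of [BC]. The Picard–Manin space has a basis consisting of the line class $e_0$ and classes $e_p$, indexed by the proper and infinitely near points of $\mathbb P^2_{\mathbb K}$.

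Field automorphisms and linear maps act by permuting the $e_p$. The standard quadratic map acts by such a permutation composed with the reflection in a root $e_0-e_p-e_{p'}-e_{p''}$. By the Noether–Castelnuovo theorem, we can therefore write $\varphi=\tau w$. Here $\tau$ is a permutation of the indices $p$, and $w$ lies in the Weyl group on a finite set $P$ of indices.

For $J\ge1$, choose a finitely supported permutation $\tau_J$ that agrees with $\tau$ on $P\cup\tau P\cup\dots\cup\tau^JP$. Then $\varphi_J=\tau_Jw$ lies in a Weyl group of finite rank. By induction,
$$\varphi_J^{\,j}e_0=\varphi^je_0\qquad(0\le j\le J).\tag{11}$$

There is an absolute constant $c_0$ such that an isometry $\psi$ of a hyperbolic space is loxodromic whenever
$$\operatorname{dist}(u,\psi^2u)>\operatorname{dist}(u,\psi u)+c_0$$
for some $u$ [CDP, Ch. 9]. By (10), this inequality holds for $u=e_0$ and some power $\psi=\varphi^j$. By (11), $\varphi_J$ is then loxodromic for all $J\ge2j$.

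McMullen [Mc] proved that an element of a Coxeter group has spectral radius $1$ or at least $\lambda_L$ in the geometric representation. So $\varphi_J$ has translation length at least $\log\lambda_L$. Hence
$$\operatorname{dist}(e_0,\varphi^Je_0)=\operatorname{dist}(e_0,\varphi_J^{\,J}e_0)\ge J\log\lambda_L.$$
Letting $J\to\infty$ gives $\lambda\ge\lambda_L$, a contradiction. ∎
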